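# The sharp Hölder threshold for interior estimates for curvature quotient equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove interior $C^{2,\alpha}$ estimates for admissible graphs with prescribed curvature quotient $\sigma_k/\sigma_l$, $k-l\le2$, when the right-hand side is merely $C^\alpha$ with $\alpha>2/3$. No convexity is assumed. For $l\ge1$ the exponent $2/3$ is sharp, and for $\alpha\le 2/3$ the optimal estimate is $C^{1,\alpha/2}$. For the scalar curvature equation every $\alpha>0$ is allowed, in every dimension, and the right-hand side may depend on the normal.

## 1. Introduction

Let $\kappa[u]$ be the principal curvatures of the graph of $u:B_R\subset\mathbb R^n\to\mathbb R$. Let $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$ and $F=(\sigma_k/\sigma_l)^{1/(k-l)}$. We study solutions of
$$\kappa[u]\in\Gamma_k,\qquad F(\kappa[u])=f(x),\qquad |Du|\le K,\qquad K^{-1}\le f\le K\quad\text{in }B_R.\tag{1}$$
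Right-hand sides $f(x,u)$ are included, since $u$ is Lipschitz.

**Known results.** For $k-l\ge3$ there are singular solutions with smooth $f$ (Urbas [U], Liu [L2]). The case $k-l=1$ with smooth $f$ goes back to Sheng–Urbas–Wang [SUW]. For $k-l=2$ and *constant* $f$, the interior curvature estimate was proved by Qiu–Yan [QY] for $k=2$ and by Han–Ma [HM] for $3\le k<n$.

For $k-l=2$ and variable $f$, the results we know restrict either the dimension [Q, FS] or the solution. Liu [L1] and Wang [W] treat convex or $\Gamma_{k+1}$-admissible graphs with smooth $f$. Liang [Li] treats $\sigma_2$ for semiconvex graphs with Lipschitz $f$. Hölder and Dini data have been treated for the Hessian equation $\sigma_2(D^2u)=f$ [CZZ, HLT].

**New results.** In Theorems A and B, $0<\alpha<1$ and $C=C(n,\alpha,R,K)$.

**Theorem A.** *Let $2\le k\le n$ and $k-l\in\{1,2\}$. Let $u\in C^{2,\alpha}_{\rm loc}(B_R)$ satisfy (1) with $[f]_\alpha\le K$.*

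*(a) For every $\alpha$, we have $[Du]_{\alpha/2;B_{R/2}}\le C$.*

*(b) If $\alpha>2/3$, then $\|D^2u\|_{C^\alpha(B_{R/2})}\le C$. The same holds if $\alpha=2/3$ and $[f]_{2/3}\le\varepsilon_0$, for a constant $\varepsilon_0(n,K)>0$.*

**Theorem B.** *Let $n\ge2$ and $F=\sqrt{\sigma_2}$. Let $u\in C^{2,\alpha}_{\rm loc}(B_R)$ satisfy (1) with*
$$|f(x)-f(y)|\le K\big(|x-y|+|Du(x)-Du(y)|\big)^\alpha .$$
*Then $\|D^2u\|_{C^\alpha(B_{R/2})}\le C$.*

This covers $\sigma_2(\kappa)=\varphi(X,\nu)$ for positive Hölder functions $\varphi$ of position and normal.

**Theorem C.** *Let $1\le l<k\le n$ and $0<\alpha\le2/3$. There are $R,K$ and smooth convex solutions $u_\epsilon$ of (1), with $[f_\epsilon]_\alpha\le K$, such that as $\epsilon\to0$,*
$$|\kappa[u_\epsilon](0)|\to\infty,\qquad [Du_\epsilon]_{\beta;B_{R/2}}\to\infty\quad\text{for every }\beta>\alpha/2.$$

The case $f\equiv1$ of Theorem A contains the main theorems of [HM] and [QY], which we do not use. Our constants are not explicit, because Section 3 argues by compactness.

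**Method.** We use maximum principles for functions of three points and never differentiate the equation. Such arguments go back to Ishii–Lions [IL]. Hung–Liu–Trudinger [HLT] used a three-point function with a sliding middle point for the $\sigma_2$ Hessian and Monge–Ampère equations. We also use the isometric pairing of tangent planes from [QY] and the augmented curvature vector from [HM].

The threshold comes from Proposition 5. Roughly, curvature $\lambda$ at scale $h$ forces $f$ to oscillate by $\lambda^2h^2+\lambda^{-1}$, and this is at least $h^{2/3}$.

## 2. Algebraic preliminaries

In Sections 2–5, $k\ge2$ and $k-l\in\{1,2\}$. Constants $c,C>0$ depend only on $n$ and $K$ unless stated otherwise. We write $A[\xi]=\langle A\xi,\xi\rangle$.

Regard $F$ as a function of symmetric matrices, equal to $0$ on $\partial\Gamma_k$ and to $-\infty$ outside $\overline\Gamma_k$. It is continuous on $\overline\Gamma_k$, monotone, concave and homogeneous of degree one, hence superadditive. If $A'\in\Gamma_k$ and $G=DF(A')$, then $G>0$ commutes with $A'$, and
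$$F(A)\le\operatorname{tr}(GA)\quad\text{for all }A,\text{ with equality at }A'.\tag{2}$$
Since $\Gamma_k\subset\Gamma_2$, we have $|A|\le\operatorname{tr}A$ on $\Gamma_k$. For $F=\sqrt{\sigma_2}$, expanding $\sigma_2$ gives
$$F(A)^2\ge F(A-\delta I)^2+\tfrac12\delta\operatorname{tr}A\qquad\text{if }\delta\ge0,\ A-\delta I\in\Gamma_2.\tag{3}$$

**Lemma 1.** *On $\Gamma_k$, the derivatives $F_i=\partial F/\partial\kappa_i$ satisfy, for all $i,j$,*
$$F_j\le C(n)\,F_i\Big(1+\frac{\kappa_i^2}{F^2+\kappa_j^2}\Big).$$

*Proof.* Normalize $F(\kappa)=1$. Put $\hat\kappa=(\kappa,-1)$ if $k-l=1$, and $\hat\kappa=(\kappa,-1,1)$ if $k-l=2$. Then $\sigma_j(\hat\kappa)=\sigma_j(\kappa)-\sigma_{j-k+l}(\kappa)$. This vanishes for $j=k$. It is nonnegative for $j<k$, because $\sigma_j(\kappa)/\sigma_{j-1}(\kappa)$ decreases in $j\le k$. So $\hat\kappa\in\overline\Gamma_k$, and $T_i:=\sigma_{k-1}(\hat\kappa|i)\ge0$. For $i\le n$ we have $T_i=(k-l)\sigma_l(\kappa)F_i$.

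Take two entries $x=\hat\kappa_i\ge y=\hat\kappa_j$, and put $p_r=\sigma_{k-r}(\hat\kappa|ij)$. Then $p_2\ge0$ and
$$p_0+(x+y)p_1+xyp_2=0,\qquad T_i=p_1+yp_2\le p_1+xp_2=T_j.$$
Newton's inequality gives $T_iT_j=p_1^2-p_0p_2\ge p_1^2/k$. Since $yT_j=xT_i-(x-y)p_1$, we get $|y|T_j\le(|x|+\sqrt k\,|x-y|)\sqrt{T_iT_j}$. Hence
$$y^2T_j\le C(x^2+y^2)T_i.$$
This also holds when $x<y$, since then $T_j\le T_i$. The lemma follows if $|\kappa_j|\ge1$. If $|\kappa_j|<1$, compare with the entry $\hat\kappa_{n+1}=-1$ to get $T_j\le T_{n+1}\le C(1+\kappa_i^2)T_i$. ∎

The next lemma trades a rank-one gain for an isotropic one.

**Lemma 2.** *Let $F(A)\ge1/K$, and let $\tau,\tilde\tau$ be unit vectors. Let $h\ge\max(1,A[\tilde\tau])$ and $0\le q\le h$. Then*
$$F\big(A+q\,\tau\otimes\tau-c\langle\tau,\tilde\tau\rangle^4qh^{-2}I\big)\ge F(A).$$

*Proof.* Choose $\delta\ge0$ so that $A'=A+q\,\tau\otimes\tau-\delta I$ has $F(A')=F(A)$. Let $G=DF(A')$. By (2), $\delta\operatorname{tr}G\ge qG[\tau]$.

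Let $\kappa_n$ be the least eigenvalue of $A'$. By concavity and symmetry, $F_n\ge\operatorname{tr}G/n$. Put $b=1+|\kappa_n|$ and $H=2I+A'/b$. The eigenvalues of $H$ are at least $\max(1,|\kappa_i|/b)$. So Lemma 1 with $j=n$ gives $G\ge c(\operatorname{tr}G)H^{-2}$. By Cauchy–Schwarz,
$$H^{-2}[\tau]\ge(H^{-1}[\tau])^2\ge\langle\tau,\tilde\tau\rangle^4/H[\tilde\tau]^2.$$
Finally, $H[\tilde\tau]\le4h$. ∎

**Lemma 3.** *Let $A\in\Gamma_k$, let $B$ be symmetric, and suppose $F(A),|B|\le\Lambda$. Let $\tau$ be a unit vector and $0<\epsilon,\rho\le\frac14$. Suppose a linear map $S$ satisfies*
$$A[Sw]\ge B[w],\qquad |Sw-w|\le\epsilon|\langle w,\tau\rangle|+\rho|w|\qquad\text{for all }w.$$
*Then $F\big(B-C\Lambda(\epsilon\,\tau\otimes\tau+\rho^2\epsilon^{-1}I)\big)\le F(A)$.*

*Proof.* Since $S^{-T}BS^{-1}\le A$, there is $t\in[0,C\Lambda]$ such that $A'=S^{-T}BS^{-1}+tI$ has $F(A')=F(A)$. Then $|A'|\le C\Lambda$ and $B\le S^TA'S$.

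Let $G=DF(A')$. Lemma 1 gives $F_j\kappa_j^2\le C\Lambda^2F_i$ for all $i,j$, so $|A'G^{1/2}|^2\le C\Lambda^2G[\tau]$. Also
$$e^2:=|(S-I)G^{1/2}|^2\le2\epsilon^2G[\tau]+2\rho^2\operatorname{tr}G.$$
Therefore
$$\operatorname{tr}(GB)\le F(A)+C\Lambda\big(e\sqrt{G[\tau]}+e^2\big)\le F(A)+C\Lambda\big(\epsilon G[\tau]+\rho^2\epsilon^{-1}\operatorname{tr}G\big).$$
Now apply (2). ∎

**Geometric notation.** The points of the graph over $x,y,z$ are $X,Y,Z$. We put $W=\sqrt{1+|Du|^2}$ and $\nu=(Du,-1)/W$. The second fundamental form $A_X$ on the tangent space $T_X$ satisfies $\langle\ddot X,\nu_X\rangle=-A_X[\dot X]$ along curves in the graph. Thus $WA_X[\dot X]=D^2u[\dot x]$.

Two graph normals $\nu,\nu'$ satisfy $1+\langle\nu,\nu'\rangle\ge c$. The map
$$O\xi=\xi-\frac{\langle\xi,\nu'\rangle}{1+\langle\nu,\nu'\rangle}(\nu+\nu')$$
is an isometry from $\nu^\perp$ to $\nu'^\perp$, and
$$|O\xi-\xi|\le C|\langle\xi,\nu'\rangle|,\qquad\langle O\xi,\nu\rangle=-\langle\xi,\nu'\rangle.\tag{4}$$

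## 3. A modulus of continuity for the gradient

**Proposition 4.** *Consider a family of $C^2$ solutions of (1) with fixed $F,R,K$. Suppose that the right-hand sides are equicontinuous, or that $F=\sqrt{\sigma_2}$. Then the gradients are equicontinuous on compact subsets of $B_R$.*

*Proof.* Suppose not. After a translation, there is a sequence $u_j\to u_\infty$, uniformly near $0$ and with $u_j(0)=0$, such that the compact set
$$\mathcal P=\bigcap_i\overline{\bigcup_{j\ge i}Du_j(B_{1/i})}$$
has diameter $d>0$. Rotate so that $p^+-p^-=de_1$ for some $p^\pm\in\mathcal P$.

**Step 1. Choice of an extreme slope.** After possibly exchanging $p^+$ and $p^-$ and reversing $e_1$, we have
$$2\sigma:=\limsup_{y\to0}\frac{u_\infty(y)-p^+\cdot y}{|y|}>0.$$
Otherwise $u_\infty\le\bar p\cdot y-\frac d2|y_1|+o(|y|)$, where $\bar p=\frac12(p^++p^-)$. Fix $0<\varepsilon<1/(n+nK^2)$. For small $r$, the function $\phi=\bar p\cdot y+\frac d{2r}(\varepsilon|y|^2-y_1^2)$ exceeds $u_\infty$ on $\partial B_r$ and equals it at $0$. So for large $j$, $u_j-\phi$ has an interior maximum. There $D^2u_j\le\frac dr(\varepsilon I-e_1\otimes e_1)$, which contradicts positivity of the mean curvature.

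In the rest of this proof, constants may also depend on $d$ and $\sigma$. Put $p^0=2p^--p^+$. Since $\mathcal P\subset\overline B_d(p^-)$, the parallelogram law gives
$$|p-p^+|^2+|p-p^0|^2\le4d^2\qquad(p\in\mathcal P).\tag{5}$$

**Step 2. The test function.** We choose parameters in the following order.

1. Take $m$ large, and then $\epsilon$ small.
2. Take $r_0$ so that $Du_j(\overline B_{2r_0})$ lies within $\epsilon/2$ of $\mathcal P$ for large $j$. Set $N=r_0^{-2}$.
3. Take $\gamma\le\epsilon$ small.
4. Take $r=|y_*|$ small, where $u_\infty(y_*)-p^+\cdot y_*>\sigma r$.
5. Take $u=u_j$ with $j$ large.

Write $x=z+ae_X$ and $y=z+be_Y$, with unit vectors $e_X,e_Y$, $|z|\le r_0$ and $0<a,b\le r_0$. Put $\theta=a/b$ and $\Xi(s)=\sqrt{1+s^2}-1$, and define
$$S_1=\frac{u(x)-u(z)}a-p^0\cdot e_X,\qquad S_2=\frac{u(y)-u(z)}b-p^+\cdot e_Y,\qquad\Phi=\epsilon e^{mS_2},$$
$$J=S_1+\Phi+\epsilon(\sqrt\theta-\theta)-\gamma\,\Xi(\log(b/r))-N|z|^2.$$
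Note that $\Phi\le\epsilon e^{2Km}$ is as small as we wish.

Test with $y=y_*$, $e_X=e_1$, $a\to0$, and points $z_j\to0$ for which $Du_j(z_j)\to p^+$ along a subsequence. This shows that $\sup J\ge2d+\epsilon e^{m\sigma}$ for suitable large $j$.

The supremum is attained with $a,b>0$. Indeed, $J\to-\infty$ as $b\to0$. Also $S_1$ is Lipschitz up to $a=0$, where $\sqrt\theta$ has infinite slope.

At the maximum, the inequality $\sqrt\theta-\theta\le(1-\theta)/2$ gives
$$\Phi\ge\epsilon(e^{m\sigma}-1)+(2d+\tfrac\epsilon2-S_1)+\tfrac12\epsilon\theta+\gamma\,\Xi+N|z|^2.$$
Every term on the right is nonnegative, by (5). Hence
$$S_2\ge\sigma/2,\qquad S_1\ge2d-\Phi,\qquad\epsilon(1+\theta)\le3\Phi,\qquad\gamma\,\Xi+N|z|^2<1.\tag{6}$$
In particular $a,b\to0$ as $r\to0$, and the maximum is interior.

**Step 3. First derivatives.** Differentiating in $x$ and $y$ and using (6), we get
$$Du(x)=p^0+(S_1+O(\Phi))e_X,\qquad Du(y)=p^++\varsigma e_Y,$$
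where $\varsigma=S_2+O(1/m)\ge\sigma/4$. By (5) and (6), $Du(x)=p^++O(\sqrt\Phi)$ and $e_X=e_1+O(\sqrt\Phi)$. The bound $|Du(y)-p^-|\le d+\epsilon$ forces $e_1\cdot e_Y\le-c$. So $Du(y)-Du(x)$ has components of size at least $c$ along both $e_X$ and $e_Y$.

Let $\tilde\tau_X\in T_X$ and $\tilde\tau_Y\in T_Y$ be the unit vectors lying over the directions $e_X$ and $e_Y$. We have shown that
$$|\langle\nu_Y,\tilde\tau_X\rangle|\ge c,\qquad|\langle\nu_X,\tilde\tau_Y\rangle|\ge c.\tag{7}$$

Now regard $J$ as a function of $X,Y,Z\in\mathbb R^{n+1}$, replacing the values of $u$ by the last coordinates. At the maximum, $D_XJ=-\mu_X\nu_X$, $D_YJ=-\mu_Y\nu_Y$ and $D_ZJ=\mu_Z\nu_Z$, where $\mu_Z>0$ and
$$\mu_X=\frac{W(x)}a,\qquad\mu_Y=\frac{m\Phi W(y)}b,\qquad\mu_Z\nu_Z=\mu_X\nu_X+\mu_Y\nu_Y-2N(z,0).\tag{8}$$
By (6), $\mu_Y/\mu_X\le Cm\Phi^2/\epsilon\le Cm\epsilon e^{4Km}$. So $\nu_Z-\nu_X$ and $\mu_Z/\mu_X-1$ are as small as we wish.

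Let $O_X:T_Z\to T_X$ and $O_Y:T_Z\to T_Y$ be the isometries in (4). By (7), the projection of $\nu_Y$ to $T_Z$ has length at least $c$. Let $\tau$ be its direction. Then (4) and (7) give
$$|\langle O_X\tau,\tilde\tau_X\rangle|\ge c,\qquad|\langle O_Y\tau,\tilde\tau_Y\rangle|\ge c.\tag{9}$$

**Step 4. Second derivatives.** For tangent vectors $\dot X,\dot Y,\dot Z$, maximality gives
$$\mu_ZA_Z[\dot Z]\ge\mu_XA_X[\dot X]+\mu_YA_Y[\dot Y]+D^2J[(\dot X,\dot Y,\dot Z)].$$
Put $U=\dot X-\dot Z$ and $V=\dot Y-\dot Z$. We have
$$D^2\Phi=m^2\Phi\,DS_2\otimes DS_2+m\Phi\,D^2S_2,\qquad m\Phi\,D_YS_2=-\mu_Y\nu_Y+O(\Phi/b).$$
Together with (6), these give
$$D^2J\ge-\frac C{a^2}|U|^2+\frac\Phi{b^2}\Big(\frac{m^2}2\langle\nu_Y,V\rangle^2-Cm|V|^2\Big)-2N|\dot Z|^2.$$

Take $\dot Z=\xi$, $\dot Y=O_Y\xi$ and $\dot X=O_X\xi+w$, with $w\in T_X$. By (4) and (8),
$$\langle\nu_Y,V\rangle=-\langle\nu_Y,\xi\rangle,\qquad|V|\le C|\langle\nu_Y,\xi\rangle|,\qquad|U|\le|w|+Ca\big(\mu_Y|\langle\nu_Y,\xi\rangle|+\sqrt N|\xi|\big).$$
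Our choices ensure that $m^2/2-Cm-Cm^2\Phi\ge1$. Hence
$$\mu_ZA_Z[\xi]\ge\mu_XA_X[O_X\xi+w]-\frac C{a^2}|w|^2+\mu_YA_Y[O_Y\xi]+\frac{c\epsilon}{b^2}\langle\tau,\xi\rangle^2-CN|\xi|^2.$$
Taking $\xi=0$ gives $A_X\le(C/a)I$, and so $|A_X|\le C/a$. Next take $w=c_1aA_XO_X\xi$ with a small constant $c_1$. Identifying the tangent spaces by $O_X$ and $O_Y$, we obtain
$$\mu_ZA_Z\ge\mu_X(A_X+caA_X^2)+\mu_YA_Y+c\epsilon b^{-2}\,\tau\otimes\tau-CN\,I.\tag{10}$$

We need two more variations, both with $z,e_X,e_Y$ fixed. Under $a\mapsto e^sa$ we have $S_1''+S_1'=aD^2u(x)[e_X]$, and similarly for $S_2$ under $b\mapsto e^sb$. Use $J''+J'\le0$, first scaling $a$ alone and then scaling $a$ and $b$ together. This gives
$$aD^2u(x)[e_X]\le-\epsilon\big(\tfrac34\sqrt\theta-2\theta\big),\tag{11}$$
$$aD^2u(x)[e_X]+m\Phi\,bD^2u(y)[e_Y]\le2\gamma.\tag{12}$$

**Step 5. The case $\theta\le1/16$.** By (11), $A_X$ has a negative eigenvalue $\kappa$ with $a\kappa^2\ge c\epsilon^2/b$. This tends to infinity as $r\to0$. Apply Lemma 2 to $A_X$, with $q=h=1$ and both vectors equal to the corresponding eigenvector. Since $\mu_X\to\infty$, (10) gives, for small $r$,
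$$F(\mu_ZA_Z-c\mu_XI)\ge\mu_Xf(x)+\mu_Yf(y).$$
Thus $\mu_Zf(z)\ge\mu_X(f(x)+c)+\mu_Yf(y)$. As $\mu_Z\le\mu_X+\mu_Y+2\sqrt N$ and $\mu_Y\le\mu_X$, this contradicts equicontinuity of the right-hand sides.

If instead $F=\sqrt{\sigma_2}$, then (3) gives $f(z)^2\ge c\operatorname{tr}A_Z$. By (10), $\operatorname{tr}A_Z\to\infty$ as $r\to0$, which contradicts $f\le K$.

**Step 6. The case $\theta>1/16$.** Let $c',C'$ denote constants that may also depend on $m$ and $\epsilon$. Now $1/a,\mu_X,\mu_Y,\mu_Z$ all lie between $c'/b$ and $C'/b$.

By (12), one of $A_X[\tilde\tau_X]$ and $A_Y[\tilde\tau_Y]$ is at most $h:=C'\gamma/b$. For small $r$, $h\ge1$. Apply Lemma 2 to that form with $q=h$, using (9). For small $\gamma$, the rank-one term in (10) is large enough to supply this $q$, and the resulting gain $(c'/\gamma)I$ absorbs $CN\,I$. Hence
$$F(\mu_ZA_Z-c'\gamma^{-1}I)\ge\mu_Xf(x)+\mu_Yf(y).$$
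By (7) and (8), $\mu_Z\le\mu_X+\mu_Y-c'/b+2\sqrt N$. Again this contradicts equicontinuity as $r\to0$.

If $F=\sqrt{\sigma_2}$, then (10) gives $\operatorname{tr}A_Z\ge c'/b$. So (3) gives $f(z)^2\ge c'/\gamma$, which is false for small $\gamma$. ∎

## 4. The three-point inequality

For $x\ne y$ and $0<t<1$, put
$$z=tx+(1-t)y,\qquad P=tX+(1-t)Y,\qquad\ell=|X-Y|,\qquad v=t(1-t)\ell^2,$$
$$g=tu(x)+(1-t)u(y)-u(z),\qquad\bar f=tf(x)+(1-t)f(y).$$
It is important that $\ell$ is the distance in $\mathbb R^{n+1}$.

**Proposition 5.** *There are $c_0,c>0$, depending only on $n$ and $K$, with the following property. Let $u\in C^2$ solve (1), let $\omega(v,z)$ be $C^2$, and suppose that $g-\omega(v,z)$ has a local maximum at $(x,y,t)$. At this point put*
$$\lambda=2\omega_v,\qquad\psi=-\frac{2v\,\omega_{vv}}{\omega_v},\qquad\delta=\frac\psi{1+(1-\psi)\lambda}.$$
*Assume that $\lambda\ge1$, that $0<\psi<1$, and that:*

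*(i) $\lambda\ell\le c_0$;*

*(ii) for some $\Theta\ge1$, $\ |\omega_z|+v|\omega_{vz}|\le\Theta\lambda v$ and $|\omega_{zz}|\le\Theta^2\lambda v\le c_0\psi\delta$;*

*(iii) either $\psi\ge\frac12$, or $|A_X|,|A_Y|\le8n\lambda$.*

*Then*
$$f(z)-\bar f\ge c\,(\lambda^2v+\delta).$$
*If $F=\sqrt{\sigma_2}$, then also $f(z)-\bar f\ge c\psi^2$.*

*Proof.* Put $s=\lambda\ell$, $e=(X-Y)/\ell$ and $\lambda'=\lambda/(t(1-t))\ge4\lambda$. Note that $\psi/(2\lambda)\le\delta\le\psi$ and $|\omega_z|\le c_0\delta$.

**Step 1. The variation formula.** Freeze $P_0=P$, $\lambda$ and $\mathbf N=(Du(z)+\omega_z,-1)$ at the maximum. Define
$$Q(V)=\langle\mathbf N,V-P_0\rangle+\tfrac\lambda2|V-P_0|^2.$$
Every triple satisfies $tQ(X)+(1-t)Q(Y)=Q(P)+\lambda v/2$. Hence
$$g-\omega=\Psi(P,v)-tQ(X)-(1-t)Q(Y),$$
where $\Psi=P_{n+1}-u(z)-\omega(v,z)+Q(P)+\lambda v/2$.

By construction, $D\Psi=0$ at the maximum. So $X$ and $Y$ are critical points of $Q$ on the graph, and $Q(X)=Q(Y)=\lambda v/2$. Since $|DQ|^2=|\mathbf N|^2+2\lambda Q$ and $s<1$, we get
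$$\mu\nu_X=\mathbf N+(1-t)se,\qquad\mu\nu_Y=\mathbf N-tse,\qquad\mu:=\sqrt{|\mathbf N|^2+\lambda^2v}\in[1,C].\tag{13}$$
The second variation is
$$t\big(\mu A_X[\dot X]-\lambda|\dot X|^2\big)+(1-t)\big(\mu A_Y[\dot Y]-\lambda|\dot Y|^2\big)+\lambda|\dot P|^2\le D^2u(z)[\dot z]+D^2\omega[(\dot v,\dot z)].\tag{14}$$
Here $\dot P=t\dot X+(1-t)\dot Y+\dot t\,\ell e$, its horizontal part is $\dot z$, and $\dot v=-2\langle\mathbf N,\dot P\rangle/\lambda$.

By (13), $\langle\mu\nu_X,e\rangle=s/2$ and $|\langle\mathbf N,e\rangle|\le s/2$. The reflection $\mathcal R$ in $e^\perp$ maps $T_X$ onto $T_Y$. It fixes their common $(n-1)$-dimensional subspace $L=\{\mathbf N,e\}^\perp$. On $T_X$ define
$$\bar A=tA_X+(1-t)\mathcal R^*A_Y.$$
By concavity, $F(\bar A)\ge\bar f$. Let $\tau\in T_X$ be the unit vector orthogonal to $L$ with $\langle\tau,e\rangle>0$. Then $|\tau-e|\le Cs$.

**Step 2. Upper bounds at the endpoints.** Put $\iota=\langle e,e_{n+1}\rangle$ and
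$$\tilde\tau=\chi\Big(e_{n+1}+2\big(s^{-1}-(1-t)\iota\big)e\Big),$$
with $\chi>0$ chosen so that $|\tilde\tau|=1$. By (13), $\tilde\tau\in T_X$. Also $|\tilde\tau-e|\le Cs$. The AM–GM inequality and $\lambda^2v=t(1-t)s^2$ give
$$\chi^{-2}=1+4\big(s^{-1}-(1-t)\iota\big)\big(s^{-1}+t\iota\big)\le1+\frac1{\lambda^2v}.$$
The same formula gives $\chi^{-2}\le17/s^2$.

In (14) take $\dot X=\tilde\tau$ and $\dot Y=\mathcal R\tilde\tau$, and choose $\dot t$ so that $\dot P=\chi e_{n+1}$. Then $\dot z=0$ and $\dot v=2\chi/\lambda$. Since $\omega_{vv}=-\psi\lambda/(4v)$, we obtain
$$\mu\bar A[\tilde\tau]\le\lambda\Big(1-\chi^2-\frac{\psi\chi^2}{\lambda^2v}\Big)\le\min\Big\{(1-\psi)\lambda,\ \lambda-\frac{\psi\lambda'}{17}\Big\}.\tag{15}$$

Next we bound $\Lambda:=\lambda+|\bar A|$. Moving only one endpoint in the same way, again with $\dot z=0$, gives $A_X[\tilde\tau]\le\lambda$ and $A_Y[\mathcal R\tilde\tau]\le\lambda$.

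Put $A^*=(1-t)A_X+t\,\mathcal R^*A_Y\in\Gamma_k$. For $\xi\in L$, the variation $\dot X=(1-t)\xi$, $\dot Y=-t\xi$, $\dot t=0$ gives $A^*[\xi]\le\lambda|\xi|^2$. Thus
$$|A^*|\le\operatorname{tr}A^*\le n\lambda+Cs|A^*|,$$
and so $|\bar A|\le\operatorname{tr}\bar A\le\operatorname{tr}A^*/(t(1-t))\le2n\lambda'$. We conclude that
$$c\psi\lambda'\le\Lambda\le C\lambda',\qquad s\Lambda\le C\sqrt{c_0}\,\psi\lambda'.\tag{16}$$
The first inequality follows from (15). The last is clear if $\psi\ge\frac12$. If $\psi<\frac12$, then (ii) gives $\lambda^2v\le2c_0\psi^2$, and (iii) gives $s\Lambda\le Cs\lambda\le C\lambda\sqrt v\,\lambda'$.

For small $c_0$, (15) and (16) imply
$$\mu\bar A[\tau]\le\lambda-\psi\lambda'/20.\tag{17}$$

**Step 3. A lower bound at the middle point.** Given $w=\xi+\zeta\tau\in T_X$ with $\xi\in L$, take $\dot X=\dot Y=\xi$ and $\dot t=\zeta/\ell$. Then $\dot P=\xi+\zeta e$ and $|\dot v|\le\ell|\zeta|$.

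Let $\varepsilon_1$ be a small constant, to be fixed before $c_0$. Put
$$E=\frac{\Theta^2\lambda v}{\varepsilon_1\psi}\le\frac{c_0\delta}{\varepsilon_1}.$$
By (ii) and $\omega_{vv}\le0$,
$$D^2\omega[(\dot v,\dot z)]\le2\Theta\lambda\ell|\zeta||w|+\Theta^2\lambda v|w|^2\le\varepsilon_1\psi\lambda'\zeta^2+2E|w|^2.$$
Let $\dot Z\in T_Z$ lie over $\dot z$, and write $W=W(z)$. Then (14) gives
$$WA_Z[\dot Z]\ge B[w]:=\mu\bar A[\xi]+(\lambda-\varepsilon_1\psi\lambda')\zeta^2-2E|w|^2.$$
By (16), $|B|\le C\Lambda$.

We have $\dot Z-\dot P=(\zeta\langle\mathbf N,e\rangle-\omega_z\cdot\dot z)e_{n+1}$. Let $O:T_Z\to T_X$ be the isometry in (4). Since $\langle\dot Z,\nu_X\rangle=\langle\dot Z-w,\nu_X\rangle$,
$$|O\dot Z-w|\le C|\dot Z-w|\le Cs|\zeta|+C\Theta\lambda v|w|.$$

Apply Lemma 3 to $WA_Z$, transported to $T_X$ by $O$, with
$$Sw=O\dot Z,\qquad\epsilon=\varepsilon_1\psi\lambda'/\Lambda,\qquad\rho=C\Theta\lambda v.$$
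By (16), if $\varepsilon_1$ and then $c_0$ are small, we have $Cs\le\epsilon\le\frac14$, $\rho\le\frac14$ and $\Lambda\rho^2/\epsilon\le Cs^2E$. Hence
$$Wf(z)\ge F\Big(\big(\mu\bar A|_L\oplus(\lambda-C\varepsilon_1\psi\lambda')\big)-CE\,I\Big).$$
Fix $\varepsilon_1$ so that $C\varepsilon_1\le1/40$. By (17), the matrix on the right dominates the block-diagonal part of
$$B':=\mu\bar A+\tfrac1{10}\psi\lambda\,\tau\otimes\tau-CE\,I.$$
That block-diagonal part is the average of $B'$ and its conjugate by the reflection in $L$. So concavity gives $Wf(z)\ge F(B')$.

**Step 4. Conclusion.** By (15), Lemma 2 applies to $\mu\bar A$ with $h=1+(1-\psi)\lambda$ and $q=\psi h/20\le\psi\lambda/10$. For small $c_0$ it gives $F(B'-c\delta I)\ge\mu\bar f$. Hence
$$Wf(z)\ge\mu\bar f+c\delta,$$
with $c$ independent of $c_0$. By (13),
$$W\le|\mathbf N|+c_0\delta\le\mu-c\lambda^2v+c_0\delta.$$
For small $c_0$, these two inequalities prove the first assertion.

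If $F=\sqrt{\sigma_2}$, apply (3) to $B'$, using $\operatorname{tr}B'\ge\psi\lambda/20$ and $\delta\lambda\ge\psi/2$. This gives $Wf(z)\ge\mu\bar f+c(\delta+\psi^2)$, and the second assertion follows in the same way. ∎

## 5. Proofs of Theorems A and B

Constants may now depend on $n,\alpha,R,K$. Fix $r=\min(R/40,1/(2K))$. For a centre $z_0$ with $B_{3r}(z_0)\subset B_R$, put
$$\eta(z)=(1-|z-z_0|^2/r^2)_+.$$
We consider triples with $|z-z_0|\le r$ and $|x-y|\le r$. They satisfy $v\le1$ and
$$g\le\frac v\ell\operatorname*{osc}_{[x,y]}Du\le K\sqrt v.\tag{18}$$
In the setting of Theorem A, Jensen's inequality gives
$$f(z)-\bar f\le[f]_\alpha\,v^{\alpha/2}.\tag{19}$$

Each step below proves an estimate at $z_0$. Letting $z_0$ vary, we may use that estimate in later steps after shrinking the ball by $3r$.

In Steps 1, 3 and 4, $\omega$ depends on a parameter $M$, and we take the least $M$ for which $g\le\omega$. We must bound $M$, so we may assume it is large. Equality will hold at a triple with $v>0$ and $\eta(z)>0$. At that triple we will have $\omega\le\lambda v\le2\omega$ and $\lambda\ge M/2$. Then (18) gives
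$$\lambda\ell\le2\operatorname*{osc}_{[x,y]}Du\le4K,\qquad\ell\le8K/M.\tag{20}$$
So the triple is interior, and Proposition 4 gives hypothesis (i) of Proposition 5.

**Step 1. A first Hölder exponent.** Let $\beta(z)=\beta_0\eta(z)^2$, where $0<\beta_0\le\alpha/2$. Take
$$\omega=2K\sqrt v\,(M\sqrt v)^{\beta(z)},\qquad M=\sup_{\eta>0}\ v^{-1/2}\Big(\frac{g_+}{2K\sqrt v}\Big)^{1/\beta(z)}.$$
We have $g/(2K\sqrt v)\le\min(\frac12,C_u\sqrt v)$, with $C_u$ depending on $u$. So the maximized quantity is at most $C_u^2\sqrt v\,2^{2-1/\beta}$, and the supremum is attained.

At the maximum put $\sigma=(M\sqrt v)^\beta\le\frac12$. Then
$$\psi=1-\beta\ge\tfrac12,\qquad2\sigma\le\lambda\sqrt v\le4K\sigma,\qquad\lambda\ge2M\sigma^{1-1/\beta}\ge M/\beta.$$
In particular $\psi\delta\ge1/(8\beta\lambda)$. The derivative bounds in (ii) hold with $\Theta=C|\log\sigma|/\eta$, where $C$ is independent of $\beta_0$. Therefore
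$$\frac{\Theta^2\lambda v}{\psi\delta}\le C\beta_0\sigma^2|\log\sigma|^2\le c_0,$$
once $\beta_0$ is fixed small. So Proposition 5 applies.

For Theorem A it gives $c\sigma^2\le v^{\alpha/2}=M^{-\alpha}\sigma^{\alpha/\beta}\le M^{-\alpha}\sigma^2$. For Theorem B it gives $c\le(\ell+\operatorname{osc}_{[x,y]}Du)^\alpha$, which fails for large $M$ by (20) and Proposition 4. In both cases $M\le C$. Taking $z=z_0$, we obtain
$$g\le Cv^{(1+\beta_0)/2}.\tag{21}$$

**Step 2. From one-sided to two-sided bounds.** We claim that a bound $g\le Cv^{(1+\beta)/2}$, with a constant $\beta\in(0,1)$, implies an interior bound for $[Du]_\beta$.

Let $(a^{ij})$ be the inverse of the induced metric at $z_0$, and rotate so that it is diagonal. By $|A|\le\operatorname{tr}A$ and Proposition 4,
$$|D^2u|\le C\sum_ia^{ii}u_{ii}$$
in a ball of uniform radius about $z_0$. Integrate this against $\prod_i(1-|x_i-z_{0,i}|/\varrho)_+$. Integrating $u_{ii}$ in $x_i$ produces $\varrho^{-1}$ times a second difference of $u$ of step $\varrho$. That second difference is at most $C\varrho^{1+\beta}$. Thus
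$$\int_{B_{\varrho/2}(z_0)}|D^2u|\le C\varrho^{n-1+\beta}.$$
Morrey's lemma [GT, Theorem 7.19] proves the claim.

In the setting of Theorem B, (21) now bounds $f$ in $C^{\alpha\beta_0}$. Hence
$$f(z)-\bar f\le Cv^{\alpha\beta_0/2}.\tag{22}$$

**Step 3. The optimal gradient estimate.** In this step and the next we take
$$\omega=M\eta^{-p}\,\Omega(v),\qquad p=2/\beta_0,$$
where $\Omega\ge v/2$ and $\Omega/2\le v\Omega'\le\Omega$. At a point of equality, (21) gives
$$\tfrac12M\eta^{-p}\le\lambda\le Cv^{(\beta_0-1)/2}.$$
We may take $\Theta=C/\eta\le Cv^{-\beta_0/4}$, so that $\Theta^2\lambda^2v\le Cv^{\beta_0/2}$. Since $\delta\ge\psi/(2\lambda)$, hypothesis (ii) holds whenever
$$Cv^{\beta_0/2}\le c_0\psi^2.\tag{23}$$

Take $\Omega=v^{(1+\beta)/2}$ with $0<\beta\le\frac12$. The supremum $M=\sup\eta^pg/\Omega$ is attained, because $g\le C_uv$. Here $\psi=1-\beta\ge\frac12$, so (23) holds for large $M$ by (20). In the setting of Theorem A, Proposition 5 and (19) give
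$$c(n,K)\,(\lambda^2v+\lambda^{-1})\le[f]_\alpha\,v^{\alpha/2}.\tag{24}$$
Choose $\beta=\alpha/2$. Then $\lambda^2v\ge M^2v^{\alpha/2}$, so $M\le C$. With Step 2, this proves Theorem A(a).

If $\alpha=2/3$ and $[f]_{2/3}\le\varepsilon_0<c(n,K)$, choose $\beta=\frac12$ instead. Then (24) is impossible, because $\lambda^2v+\lambda^{-1}\ge v^{1/3}$. So $M$ cannot be large, and in this endpoint case
$$g\le Cv^{3/4}.\tag{25}$$

**Step 4. The curvature bound.** Assume the hypotheses of Theorem A(b) or Theorem B. Take $\Omega=v/(1+v^\gamma)$, with a small constant $\gamma<\beta_0/4$. Direct computation gives
$$\gamma v^\gamma\le\psi\le4\gamma v^\gamma.$$

We first check that $M=\sup\eta^p(1+v^\gamma)g/v$ is attained with $v>0$. Write $x=z+(1-t)he'$ and $y=z-the'$, with $|e'|=1$. In terms of divided differences along this line,
$$\frac gv=\frac{u[x,z,y]}{1+u[x,y]^2}.$$
Since $u\in C^{2,\alpha}_{\rm loc}$, this extends to a $C^\alpha$ function of $(z,e',h,t)$ for $0\le h\le r$ and $0\le t\le1$. So the supremum is attained on this compact set.

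Suppose it is attained where $v=0$. Changing $h$ and $t$ by at most $\epsilon$, we can reach $v\ge\epsilon^3/2$. This changes $\eta^pg/v$ by $O(\epsilon^\alpha)$ and multiplies it by at least $1+\epsilon^{3\gamma}/2$. As $3\gamma<\alpha$, this contradicts maximality.

Next we check (iii). The configurations with $h=0$ show that $\eta^pA\le2M\,I$ at every point, and so $\eta^p|A|\le2nM$. At the maximum, (20) gives
$$|\eta(x)^p-\eta(z)^p|\le C\ell\le C/\lambda\le C\eta(z)^p/M,$$
and likewise for $y$. Hence $|A_X|,|A_Y|\le4nM\eta(z)^{-p}\le8n\lambda$.

Finally, (23) holds for large $M$, since $2\gamma<\beta_0/2$. So Proposition 5 applies, with $\delta\ge cv^\gamma/\lambda$. There are three cases.

- If $\alpha>2/3$ in Theorem A, then AM–GM and (19) give $v^{(1+2\gamma)/3}\le\lambda^2v+v^\gamma/\lambda\le Cv^{\alpha/2}$.
- In the endpoint case, (25) gives $\lambda\le Cv^{-1/4}$. Hence $v^{1/4+\gamma}\le Cv^{1/3}$.
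- In Theorem B, (22) gives $v^{2\gamma}\le Cv^{\alpha\beta_0/2}$.

In each case, for small $\gamma$ the exponent on the left is smaller than the one on the right. So $v\ge c$, and (20) gives $M\le C$. Thus $|D^2u(z_0)|\le C$.

**Step 5. The $C^{2,\alpha}$ bound.** The curvature matrices now lie in a fixed compact set $\mathcal K\subset\Gamma_k$. On $\mathcal K$, $F$ agrees with the concave, uniformly elliptic operator
$$\tilde F(A)=\min_{A'\in\mathcal K}\operatorname{tr}(DF(A')A).$$
So $u$ solves $\tilde F(b\,D^2u\,b)=f$, where $b=W^{-1/2}(I+Du\otimes Du)^{-1/2}$ is Lipschitz and $[f]_\alpha\le C$. The Evans–Krylov and Caffarelli estimates [CC, Theorems 6.6 and 8.1] bound $D^2u$ in $C^{\alpha_1}$ for some $\alpha_1\in(0,\alpha)$.

For small $h\in\mathbb R^n$, the function $u(\cdot+h)-u$ then solves a linear uniformly elliptic equation with $C^{\alpha_1}$ coefficients. Its right-hand side $f(\cdot+h)-f$ has $C^{\alpha_1}$ norm at most $C|h|^{\alpha-\alpha_1}$. The Schauder estimate gives
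$$|D^2u(x+h)-2D^2u(x)+D^2u(x-h)|\le C|h|^\alpha.$$
For a bounded function and $\alpha<1$, this second-difference bound implies an interior $C^\alpha$ bound. Theorems A and B follow. ∎

## 6. Sharpness: proof of Theorem C

Let $m=1/\alpha-1/2$. The hypothesis $\alpha\le2/3$ says exactly that $m\ge1$. For small $\epsilon>0$ and $|\theta|\le\frac12$, define
$$\varrho(\theta)=\frac d{d\theta}\big[\theta(\epsilon+\theta^2)^m\big],\qquad x_1(\theta)=\int_0^\theta\varrho(s)\cos s\,ds,\qquad r(\theta)=1-\int_0^\theta\varrho(s)\sin s\,ds.$$
Then $\varrho>|\theta|^{2/\alpha-1}$ and $\frac34\le r\le1$.

Rotate the curve $(x_1,r)$ about the $x_1$-axis. Over $B_R$ with $R=2^{-1-2/\alpha}$, the lower half of this hypersurface is the smooth convex graph
$$u_\epsilon=-\sqrt{r^2-x_2^2-\dots-x_n^2}.$$
Its gradient is bounded uniformly in $\epsilon$. Its principal curvatures are $1/\varrho$, and $\mu=\cos\theta/r$ with multiplicity $n-1$. Therefore
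$$f_\epsilon^{\,k-l}=\frac{\binom{n-1}{k-1}\mu^{k-1}+\varrho\binom{n-1}k\mu^k}{\binom{n-1}{l-1}\mu^{l-1}+\varrho\binom{n-1}l\mu^l}.$$
Since $l\ge1$, this is a smooth positive function of $(\varrho,\mu)\in[0,\infty)\times(0,\infty)$. So $f_\epsilon$ has uniform positive upper and lower bounds.

Since $m\ge1$, both $\varrho$ and $\mu$ are Lipschitz functions of $\theta^2$, uniformly in $\epsilon$. Hence so is $f_\epsilon$. Moreover,
$$|x_1(\theta)-x_1(\theta')|\ge c\big||\theta|^{2/\alpha}-|\theta'|^{2/\alpha}\big|\ge c|\theta^2-\theta'^2|^{1/\alpha}.$$
It follows that $[f_\epsilon]_\alpha\le C$.

At the origin, $1/\varrho=\epsilon^{-m}\to\infty$. On the $x_1$-axis, $\partial_1u_\epsilon=\tan\theta$, and $x_1(\sqrt\epsilon)\le C\epsilon^{1/\alpha}$. Thus $[Du_\epsilon]_{\beta;B_{R/2}}\ge c\,\epsilon^{1/2-\beta/\alpha}$, which tends to infinity for $\beta>\alpha/2$. ∎

**Remark 1.** When $m=1$, $f_\epsilon$ is a function of the normal component $\nu_1=\sin\theta$, with every derivative bounded uniformly in $\epsilon$. So Theorem B has no analogue for $l\ge1$. Failure of curvature estimates for quotients with normal-dependent data was first shown in [GRW].

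**Remark 2.** The exponent $2/3$ is special to curvature equations. For the Hessian equation $F(D^2u)=f$ with $l\ge1$, no $\alpha<1$ suffices. To see this, take $u=\phi(x_1)+\frac12\sum_{i\ge2}x_i^2$ with $\phi''=(\epsilon+x_1^2)^{-\alpha/2}$ and $\phi'(0)=0$. Then $Du$ is bounded and $f$ is a smooth positive function of $1/\phi''$, so it is bounded in $C^\alpha$. But $\phi''(0)\to\infty$.
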